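\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Uniruled caps and Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a closed contact $3$-manifold has a uniruled cap in the sense of Li, Mak and Yasui. We prove that each of its minimal strong fillings deforms to a Stein filling, and that each of its Liouville fillings is homotopic to a Weinstein domain, unique up to Weinstein homotopy. No assumption is made on the genus of a supporting open book. The main step solves a Levi problem for tame almost complex structures in the complement of a symplectic surface with positive Chern number.
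\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main result}

Let $(Y,\xi)$ be a closed oriented $3$-manifold with a positive cooriented contact structure. A \emph{strong filling} of $(Y,\xi)$ is a compact connected symplectic manifold $(W,\omega)$ with $\partial W=Y$ such that, near $Y$, the form $\omega$ has a primitive $\lambda$ restricting to a positive contact form $\alpha$ for $\xi$. It is a \emph{Liouville filling} if $\lambda$ is defined on all of $W$. It is \emph{Weinstein} if, in addition, the vector field $\omega$-dual to $\lambda$ is gradient-like for a Morse function having $Y$ as its regular maximal level set. By a theorem of Eliashberg, every Weinstein structure is homotopic to one coming from a Stein structure \cite[Theorem 1.1]{CE}. A filling is \emph{minimal} if it contains no \emph{exceptional sphere}, that is, no embedded symplectic sphere of square $-1$.

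A \emph{cap} $(P,\omega)$ is defined like a strong filling, except that $\partial P=-Y$ and $P$ may have several components, each with boundary. If $\beta$ is a cutoff function equal to $1$ near $\partial P$, then $\omega-d(\beta\lambda)$ represents a class $[\omega,\alpha]\in H^{2}(P,\partial P;\R)$. Following Li, Mak and Yasui \cite{LMY}, we call the cap \emph{uniruled} if
\[
c_{1}(P)\cdot[\omega,\alpha]>0 .
\]

In general the three kinds of filling differ. McDuff \cite{Mc91} found Liouville $4$-manifolds with disconnected boundary, which cannot be Weinstein. Ghiggini \cite{Gh} and Bowden \cite{Bo} found connected contact manifolds which are respectively strongly fillable and Liouville fillable, but have no Stein filling. It is therefore a basic problem to decide for which $(Y,\xi)$ all minimal fillings are Stein up to deformation.

The known positive answers come from structure theorems for fillings. They include the results of Eliashberg \cite{El} and McDuff \cite{Mc90} for $S^{3}$ and certain lens spaces, and of Ohta and Ono \cite{OO} for links of simple singularities. Wendl \cite{We10} proved the statement for every contact manifold supported by a planar open book, by foliating the filling with holomorphic curves of genus zero. His method has been extended to planar spinal open books \cite{LVW,MRW}. Planar contact manifolds have uniruled caps, and it is shown in \cite{LMY} that homological restrictions familiar from the planar case hold whenever such a cap exists. This leaves the question of whether Wendl's theorem holds in that generality. Our main result is that it does.

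\begin{theorem}\label{t:main}
Assume that $(Y,\xi)$ has a uniruled cap.
\begin{enumerate}
\item Every minimal strong filling of $(Y,\xi)$ can be deformed through strong fillings to a Weinstein filling, and hence to a Stein filling.
\item Every Liouville filling of $(Y,\xi)$ is homotopic through Liouville fillings to a Weinstein filling.
\item Two Weinstein structures on a filling of $(Y,\xi)$ which are homotopic as Liouville structures are homotopic as Weinstein structures.
\end{enumerate}
\end{theorem}

For general Weinstein domains, the question answered in (3) is recorded as open in \cite{AGEN}.

We deduce the theorem from a statement about plurisubharmonic functions. Call a closed, connected, embedded symplectic surface $C$ \emph{positive} if $c_{1}(C)>0$ and $C\cdot C\ge0$, where $c_{1}$ is the Chern class of the ambient $4$-manifold. By the adjunction formula, the second condition only excludes exceptional spheres.

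\begin{theorem}\label{t:levi}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold and $J$ any $\omega$-tame almost complex structure. Let $Z\subset X$ be a compact set whose complement contains a positive surface. Then either $Z$ contains a closed $J$-holomorphic curve, or there is a strictly $J$-plurisubharmonic function near $Z$.
\end{theorem}

The proof goes as follows. If neither alternative holds, then $Z$ contains a compact set $K$ which satisfies a local maximum principle and contains no closed curve. An almost complex version of Oka's lemma shows that closed curves of bounded area in $X\setminus K$ stay a definite distance from $K$. We then consider the curves of least area among those with Chern number at least $2$. They sweep out a compact set, and a second variation argument shows that this set has no boundary point, apart from points on finitely many spheres. This is impossible. These curves may break into two curves of Chern number $1$, which need not move in the required direction, and we handle this by moving their unbranched double covers instead. Finally, we construct a positive surface in any uniruled cap, after adding a collar.

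Here are two consequences of Theorem \ref{t:main}.

\begin{corollary}\label{c:domains}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold with $c_{1}\cdot[\omega]>0$. Every $4$-dimensional Liouville domain which embeds symplectically in $X$ is homotopic to a Weinstein domain. In particular this holds for the complement of a standard tubular neighborhood of any symplectic surface Poincar\'e dual to a positive multiple of $[\omega]$.
\end{corollary}

\begin{proof}
The closure of the complement of the domain is a cap. Since $\lambda$ extends over the domain, $c_{1}\cdot[\omega,\alpha]=c_{1}\cdot[\omega]>0$. The complements in the second statement are Liouville domains; see \cite{Gi17}.
\end{proof}

Giroux \cite{Gi17} showed that suitably chosen Donaldson hypersurfaces of large degree have Weinstein complements. The corollary applies to every such surface in $X$, of any degree.

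\begin{corollary}
Let $(Y,\xi)$ be supported by an open book whose page has genus $g$ and $b\ge2g-1$ boundary components. Assume that the monodromy becomes the boundary multitwist after composition with right-handed Dehn twists along homologically nontrivial curves. Then the conclusions of Theorem \ref{t:main} hold for $(Y,\xi)$.
\end{corollary}

\begin{proof}
Legendrian surgery gives an exact cobordism from $Y$ to the Boothby--Wang bundle of Euler number $-b$ over a surface $\Sigma$ of genus $g$. The latter is capped by a disk bundle with $\Sigma\cdot\Sigma=b$. There $[\omega,\alpha]$ is dual to a positive multiple of $[\Sigma]$, and $c_{1}(\Sigma)=b+2-2g>0$. Adding an exact cobordism to a cap does not change $c_{1}\cdot[\omega,\alpha]$.
\end{proof}

\begin{remark}
The inequality $c_{1}(C)>0$ in Theorem \ref{t:levi} is sharp. Take the standard torus $\R^{4}/\Z^{4}$, the hypersurface $Z=\{x_{4}=0\}$, and a constant tame $J$ for which the plane $TZ\cap JTZ$ is irrational. Then $Z$ is foliated by noncompact holomorphic curves, so both alternatives fail. Its complement contains the symplectic torus $\{x_{3}=0,\ x_{4}=\frac12\}$, which has $c_{1}=0$.
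\end{remark}

\begin{remark}
Several of the ideas have precedents. Ivashkovich and Shevchishin \cite{IS} combined a continuity principle with moving spheres of positive Chern number to study envelopes of meromorphy in complex surfaces. Local maximum sets are due to S\l odkowski \cite{Sl}, and their role in the integrable Levi problem is developed in \cite{ST,Si}. The indefiniteness of a second variation at a cusp, which drives Proposition \ref{p:saddle}, is Shevchishin's saddle point property \cite{Sh}. The treatment of double covers in Proposition \ref{p:generic} is an elementary case of the method of \cite{We23}. The surface in Section \ref{s:surface} is closed up by a page of the open book of Giroux and Mohsen \cite{Gi02}.
\end{remark}

\subsection{Outline of the paper}
Sections \ref{s:psh} and \ref{s:curves} collect the facts we need about plurisubharmonic functions and closed holomorphic curves. Section \ref{s:general} proves the compactness theorem in the complement of a local maximum set, and shows that evaluation maps have no local maxima. The positive surface is built in Section \ref{s:surface}. Both theorems are proved in Section \ref{s:proof}. One estimate on a Levi form is postponed to Appendix \ref{a:details}.

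\section{Background on plurisubharmonic functions}\label{s:psh}

The \emph{Levi form} of a smooth function $f$ on an almost complex manifold is the quadratic form
\[
\Lev_{f}(v)=-d(df\circ J)(v,Jv).
\]
Every tangent vector $v$ equals $du(0)1$ for some small $J$-holomorphic disk $u$, and then $\Lev_{f}(v)=\Delta(f\circ u)(0)$. We say that $f$ is \emph{plurisubharmonic} if $\Lev_{f}\ge0$, and \emph{strictly} so if $\Lev_{f}$ is positive definite. Writing $|df|_{v}^{2}=df(v)^{2}+df(Jv)^{2}$, we have
\begin{equation}\label{e:chain}
\Lev_{\chi\circ f}(v)=\chi'(f)\,\Lev_{f}(v)+\chi''(f)\,|df|_{v}^{2}.
\end{equation}
The first lemma is standard; compare \cite{CE,DS}.

\begin{lemma}\label{l:weinstein}
Let $(W,\omega)$ be a strong filling of $(Y,\xi)$, and let $J$ be $\omega$-tame with $J\xi=\xi$ along $Y$. Then no closed $J$-holomorphic curve in $W$ meets $Y$.

If $W$ has a strictly plurisubharmonic function, then it has one, $\phi$, which is Morse and has $Y=\phi^{-1}(0)$ as its regular maximal level set. For any such $\phi$, the form $\lambda_{\phi}=-d\phi\circ J$ defines a Weinstein filling, and the forms $(1-t)\omega+t\,d\lambda_{\phi}$, $t\in[0,1]$, define strong fillings of $(Y,\xi)$.
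\end{lemma}

\begin{proof}
Let $\rho\le0$ be a defining function for $Y$. The restriction of $-d\rho\circ J$ to $Y$ is a positive multiple of $\alpha$, so $\Lev_{\rho}$ is positive on $\xi$. After replacing $\rho$ by $e^{N\rho}-1$ with $N$ large, \eqref{e:chain} shows that $\rho$ is strictly plurisubharmonic on a collar $\{\rho\ge-2\delta\}$. The maximum principle gives the first claim.

Let $f$ be strictly plurisubharmonic on $W$. Choose a convex $\chi$ which is constant on $(-\infty,-2\delta]$, has $\chi'>0$ elsewhere, and has $\chi(0)=0$. Choose a cutoff $\beta$ equal to $0$ near $Y$ and to $1$ on $\{\rho\le-\delta\}$. For small $\ep>0$ the function $\chi(\rho)+\ep\beta f$ is strictly plurisubharmonic, and a small interior perturbation of it is the required $\phi$.

The form $d\lambda_{\phi}$ tames $J$, so it is symplectic. Its Liouville field $V$ satisfies $d\phi(V)=d\lambda_{\phi}(V,JV)\ge c|V|^{2}$, and $|V|$ is comparable to $|d\phi|$. Thus $V$ is gradient-like for $\phi$. The interpolating forms also tame $J$, and their primitives $(1-t)\lambda+t\lambda_{\phi}$ restrict on $Y$ to positive multiples of $\alpha$.
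\end{proof}

\begin{definition}
A nonempty compact set $K$ is a \emph{local maximum set} if, whenever $f$ is strictly plurisubharmonic near a point $x\in K$, the restriction $f|_{K}$ does not have a local maximum at $x$.
\end{definition}

\begin{lemma}\label{l:kernel}
If there is no strictly plurisubharmonic function near a compact set $Z$, then $Z$ contains a local maximum set.
\end{lemma}

\begin{proof}
Consider the compact subsets of $Z$ near which there is no such function. They are nonempty. They are also closed under intersections of chains, since a neighborhood of the intersection contains a member of the chain. By Zorn's lemma there is a minimal one, $K$.

Suppose that $f$ is strictly plurisubharmonic on a closed ball $B$ about $x\in K$, and that $f\le f(x)=0$ on $K\cap B$. After subtracting a small multiple of the squared distance to $x$, we have $f\le-2c<0$ on $K\cap\partial B$. Let $\chi$ be convex, zero on $(-\infty,-c]$, and with $\chi'>0$ elsewhere. Extending $\chi\circ f$ by zero gives a plurisubharmonic function $f_{1}$ near $K$. It is strictly plurisubharmonic on the neighborhood $U=\{f>-c\}\cap\operatorname{int}B$ of $x$.

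By minimality, some smooth function $f_{2}$ is strictly plurisubharmonic near $K\setminus U$. Then $f_{2}+Nf_{1}$ is strictly plurisubharmonic near $K$ for large $N$, a contradiction.
\end{proof}

\section{Background on pseudoholomorphic curves}\label{s:curves}

Throughout this section and the next, $(X,\omega)$ is a closed symplectic $4$-manifold and $J$ is $\omega$-tame. Our general reference is \cite{MS}.

\subsection{Basic properties and compactness}
A \emph{curve} is a nonconstant $J$-holomorphic map $u:(\Sigma,j)\to X$ from a closed connected Riemann surface. Its \emph{area} is $\int u^{*}\omega$. We identify a simple curve with its image. A simple curve has finitely many critical points and noninjective points, and two distinct simple curves meet positively in finitely many points. A simple curve of genus $g$ in the class $A$ satisfies
\begin{equation}\label{e:adj}
A\cdot A\ge c_{1}(A)+2g-2,
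\end{equation}
with equality exactly when it is embedded.

Let $J_{n}\to J$, and let $C_{n}$ be simple $J_{n}$-holomorphic curves of bounded area. They lie in finitely many homology classes, so their genera are bounded by \eqref{e:adj}. By Gromov compactness, a subsequence has constant class $\sum m_{i}[C_{i}']$ and converges in the Hausdorff sense to $\bigcup C'_{i}$. Here the $C'_{i}$ are finitely many simple $J$-holomorphic curves and $m_{i}\ge1$.

We will use three standard modifications of curves.

\begin{lemma}\label{l:modify}
\begin{enumerate}
\item On a small disk about a critical point, a simple curve is a uniform limit of $J$-holomorphic immersions.
\item Every neighborhood of a simple curve contains a connected embedded symplectic surface in the same homology class.
\item Let $C$ be a positive surface and $S$ an exceptional sphere, both $J$-holomorphic, and let $U$ be a neighborhood of $C\cup S$. Then $S$ can be blown down within $U$, and the resulting modification of $U$ contains a positive surface.
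\end{enumerate}
\end{lemma}

\begin{proof}
For (1), see \cite{Mc94}. Using (1) one perturbs a simple curve to a symplectic immersion with positive transverse double points, and smoothing these gives (2).

For (3), perturb $C$ so that it meets a standard neighborhood of $S$ in $m=C\cdot S\ge0$ fibers; see \cite{Mc94} and \cite[Lemma 2.3]{Go}. Blowing down replaces this neighborhood by a ball, and the fibers by $m$ complex disks through its center. Smoothing the multiple point gives a connected surface with Chern number $c_{1}(C)+m$ and square $C\cdot C+m^{2}$.
\end{proof}

\subsection{Fredholm theory}\label{s:fredholm}
The linearization of the equation $du+J\,du\,j=0$ in the pair $(j,u)$ is
\[
\D(y,\eta)=D\eta+J\,du\,y,\qquad y\in\Omega^{0,1}(T\Sigma),\quad \eta\in\Gamma(u^{*}TX),
\]
where $D$ is a real linear Cauchy--Riemann operator. The curve is \emph{regular} if $\D$ is onto. In that case every element of $\ker\D$ is the velocity of a smooth path of solutions $(j_{s},u_{s})$. Embedded curves with $c_{1}>0$ are always regular \cite{HLS}.

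Each vector field $w$ on $\Sigma$ gives a \emph{trivial} element $(L_{w}j,du(w))$ of $\ker\D$. The dimension of the kernel modulo trivial elements, minus the dimension of the cokernel, is
\[
\ind(u)=2c_{1}(u)+2g-2 .
\]
For a real line bundle $\Lambda\to\Sigma$ with structure group $\{\pm1\}$, let $\D_{\Lambda}$ be the operator obtained by tensoring all bundles with $\Lambda$. It satisfies the same index formula. The operator of the unbranched double cover determined by $\Lambda$ splits as $\D\oplus\D_{\Lambda}$.

Suppose that $du$ vanishes at $z_{1},\dots,z_{r}$ to orders $k_{1},\dots,k_{r}$, and put $\kappa=\sum k_{i}$. The image of $du$ extends to a complex line subbundle $T\subset u^{*}TX$ of degree $2-2g+\kappa$. The operator $D$ induces a real linear Cauchy--Riemann operator on the normal bundle $N_{u}=u^{*}TX/T$; see \cite{IS,We10b}.

\begin{lemma}\label{l:tangential}
Let $w$ be a vector field which is smooth away from the $z_{i}$, and meromorphic near each $z_{i}$ with a pole of order at most $k_{i}$. Then $(L_{w}j,du(w))$ extends to a smooth element of $\ker\D$.

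For any $\Lambda$, the elements $(y,\eta)\in\ker\D_{\Lambda}$ with $\eta\in\Gamma(T\otimes\Lambda)$ form a space of dimension at most $2\kappa$ modulo trivial elements.
\end{lemma}

\begin{proof}
The pair $(L_{w}j,du(w))$ solves the linearized equation away from the $z_{i}$. Near $z_{i}$ we have $L_{w}j=0$ and $du(w)$ is bounded, so the singularity is removable.

For the second claim, write $\eta=du(w)$ away from the $z_{i}$. The equation gives $y=L_{w}j$, so $\dbar w$ extends smoothly. Since $|w|=O(|z-z_{i}|^{-k_{i}})$, near $z_{i}$ the field $w$ is the sum of a smooth field and a principal part of order at most $k_{i}$. If all the principal parts vanish, the element is trivial.
\end{proof}

\subsection{Cusps and jets}\label{s:jets}
Take coordinates centered at a critical point and at its image, with $J(0)=i$. Then $\dbar u=O(|z|^{3})$, so
\[
u(z)=az^{2}+bz^{3}+O(|z|^{4}),\qquad a,b\in\C^{2}.
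\]
The point is an \emph{ordinary cusp} if $a$ and $b$ are linearly independent over $\C$.

We will use jet transversality in the following form \cite{Sh,Oh,Ze}. Consider the universal moduli space of simple curves with distinct marked points $z_{i}$, where $J$ ranges over tame structures of class $C^{\ell}$ with $\ell$ large. Requiring $du$ to vanish to order $k_{i}\ge0$ at $z_{i}$ defines a Banach submanifold of codimension $4\sum k_{i}$. On this submanifold, the following data define a submersion: the points $u(z_{i})$, the leading Taylor coefficients at the $z_{i}$, and the coefficients $b$ at those $z_{i}$ with $k_{i}=1$.

\section{Local maximum sets and moduli spaces of curves}\label{s:general}

\subsection{Compactness in the complement of a local maximum set}
Fix a $J$-Hermitian metric on $X$ with distance function $d$, and set
\[
F(x,y)=-\log d(x,y)^{2}.
\]
The next lemma replaces Oka's lemma. Its constants do not depend on the disk. It is proved in Appendix \ref{a:details}.

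\begin{lemma}\label{l:oka}
There are $\delta,c>0$ with the following property. Let $u$ be an immersed $J$-holomorphic disk, let $0<d(x,u(0))<\delta$, and assume that $0$ is a critical point of $d(x,u(\cdot))$. Then there is a smooth $\C$-valued function $\zeta$ near $x$, with $\zeta(x)=0$, such that $f(x')=F(x',u(\zeta(x')))$ satisfies
\[
\Lev_{f}(v)\ge-c\,(1+|df|_{v})\qquad\text{for all unit vectors }v\in T_{x}X .
\]
\end{lemma}

\begin{lemma}\label{l:subcurve}
Let $Z$ be a finite union of simple curves, and let $Z_{0}\subset Z$ be a compact set containing none of them. Then there is a strictly plurisubharmonic function near $Z_{0}$.
\end{lemma}

\begin{proof}
Otherwise $Z_{0}$ contains a local maximum set $K$, by Lemma \ref{l:kernel}. Let $Z^{*}$ be $Z$ with its finitely many singular points removed. We claim that $K\cap Z^{*}$ is open in $Z^{*}$.

If not, choose a holomorphic coordinate $z$ on $Z^{*}$ centered at a boundary point of this set, and a point $z'\notin K$ close to $0$. The strictly subharmonic function $|z-z'|^{-1}$ has a local maximum on $K$ at a point nearest to $z'$. Extend it to $X$ and add a large multiple of $d(\cdot,Z)^{2}$. Along $Z^{*}$, the Levi form of $d(\cdot,Z)^{2}$ is nonnegative with kernel $TZ^{*}$. So the sum is strictly plurisubharmonic near the maximum point, a contradiction.

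Thus $K\cap Z^{*}$ is a union of components of $Z^{*}$, and it is empty by the assumption on $Z_{0}$. Hence $K$ is finite. But a local maximum set has no isolated points.
\end{proof}

\begin{theorem}\label{t:compact}
Let $K\subset X$ be a local maximum set which contains no curve. For each $E>0$ there is an $\ep>0$ such that every curve of area at most $E$ in $X\setminus K$ has distance greater than $\ep$ from $K$.
\end{theorem}

\begin{proof}
Suppose not. Then there are simple curves $C_{n}\subset X\setminus K$ converging to a finite union $Z$ of simple curves with $Z\cap K\ne\emptyset$. Lemma \ref{l:subcurve} gives an open set $U\supset Z\cap K$ and a function $g_{0}$ which is strictly plurisubharmonic near $\bar U$. Put $g=N_{2}e^{N_{1}g_{0}}$. By \eqref{e:chain},
\[
\Lev_{g}(v)-c|dg|_{v}=N_{1}N_{2}e^{N_{1}g_{0}}\big(\Lev_{g_{0}}(v)+N_{1}|dg_{0}|_{v}^{2}-c|dg_{0}|_{v}\big).
\]
Choosing first $N_{1}$ and then $N_{2}$ large, we obtain
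\begin{equation}\label{e:g}
\Lev_{g}(v)>c\,(1+|dg|_{v})+1
\end{equation}
for all unit vectors $v$ over $\bar U$.

Let $(x_{n},y_{n})$ maximize $F(x,y)+g(x)$ on $(K\cap\bar U)\times C_{n}$. The maxima are finite and tend to infinity. Hence $d(x_{n},y_{n})\to0$, and the $x_{n}$ accumulate only on $Z\cap K$. Fix $n$ with $x_{n}\in U$ and $d(x_{n},y_{n})<\delta$. We may take $y_{n}$ to be any point of $C_{n}$ nearest to $x_{n}$.

Assume first that some nearest point is the center of an immersed disk in $C_{n}$. Let $f$ be given by Lemma \ref{l:oka} at $x_{n}$, and put $k=f+g$. Then $k|_{K}$ has a local maximum at $x_{n}$. Since $|df|_{v}\le|dk|_{v}+|dg|_{v}$, inequality \eqref{e:g} gives
\[
\Lev_{k}(v)>1-c|dk|_{v}
\]
for unit vectors at $x_{n}$. By \eqref{e:chain}, $e^{Nk}$ is strictly plurisubharmonic near $x_{n}$ when $N\ge c^{2}$. This contradicts the definition of a local maximum set.

In the remaining case all nearest points are critical values, so there are finitely many. Parametrize a branch through one of them by a small closed disk $u:\Delta\to C_{n}$ on which $0$ is the only nearest point. Replace $g$ by $g-d(\cdot,x_{n})^{4}$. Then \eqref{e:g} still holds on a small closed ball $B\subset U$ about $x_{n}$, and $(x_{n},0)$ is the only maximum point of $F(x,u(z))+g(x)$ on $(K\cap B)\times\Delta$. Replace $u$ by a nearby $J$-holomorphic immersion, using Lemma \ref{l:modify}(1). The new maximum is attained near $(x_{n},0)$, and the previous paragraph again gives a contradiction.
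\end{proof}

\subsection{Maxima of evaluation maps}

\begin{proposition}\label{p:generic}
Let $\mathcal H$ be a countable set of smooth functions on $X$. For a $C^{\infty}$-dense set of tame $J$, every simple curve $u$ has the following properties.
\begin{enumerate}
\item $\D_{\Lambda}$ is onto for every $\Lambda$. So $u$ and its unbranched double covers are regular.
\item Let $h\in\mathcal H$ and $z_{0}\in\Sigma$. Suppose that $dh\ne0$ at $u(z_{0})$ and that $dh(\eta(z_{0}))=0$ for all $(y,\eta)\in\ker\D$. Then $z_{0}$ is not a critical point of $u$, and all critical points of $u$ are ordinary cusps.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix the genus, the homology class, the orders $k_{1},\dots,k_{r}\ge1$ of the critical points, and the choice of $\Lambda$ or $h$. Write $i=\ind(u)$. We show that the structures of class $C^{\ell}$ for which a failure occurs form a meagre set, for all large $\ell$. The usual exhaustion argument of Taubes \cite[Section 3.2]{MS} then gives a residual set of smooth structures for each choice, and there are countably many choices.

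\emph{Step 1: the strata.} For (1), let $\St$ be the universal moduli space of simple curves with critical points of the given orders, and let $Q=\D_{\Lambda}$. By Section \ref{s:jets}, the projection of $\St$ to the space of almost complex structures is Fredholm of index
\[
i+2r-4\kappa\le i-2\kappa .
\]

For (2), the hypothesis and Lemma \ref{l:tangential} imply that $dh$ vanishes on $T_{z_{0}}$. We add the marked point $z_{0}$ and impose this condition, which has codimension $2$. The index is again $i+2r-4\kappa$. The conclusion of (2) can fail in three ways:
\begin{itemize}
\item some $k_{m}\ge2$, in which case $r\le\kappa-1$;
\item some critical point of order $1$ has $a\wedge b=0$, a condition of codimension $2$;
\item $z_{0}$ is one of the critical points, which removes two parameters.
\end{itemize}
In each case we get a universal space $\St$ whose projection has index at most $i-2\kappa-2$. On it we put
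\[
Q(y,\eta)=\big(\D(y,\eta),\,dh(\eta(z_{0}))\big).
\]
The trivial elements lie in $\ker Q$.

For both (1) and (2), a failure gives a point of $\St$ at which $Q$ is not onto.

\emph{Step 2: normal components.} Let $p$ be such a point, and let $\mathcal N$ be the space of normal components $\eta^{N}$ of elements of $\ker Q_{p}$. Modulo trivial elements, $\ker Q_{p}$ has dimension at least $i+1$ in case (1), and at least $i$ in case (2). By Lemma \ref{l:tangential}, $\dim\mathcal N$ is at least $i+1-2\kappa$ or $i-2\kappa$ respectively. In both cases $\dim\mathcal N$ exceeds the index of the projection of $\St$.

\emph{Step 3: varying $J$.} Near $p$, restrict $y$ to a finite dimensional space, depending smoothly on $j$, which spans modulo the tensors $L_{w}j$. This changes neither the image of $Q$ nor $\mathcal N$, and it makes $Q$ a $C^{1}$ family of Fredholm operators. The points near $p$ at which $Q$ has the same corank as $Q_{p}$ are the zeros of a $C^{1}$ map
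\[
\Phi:\St\to\operatorname{Hom}(\ker Q_{p},\coker Q_{p}),
\]
whose derivative at $p$ is induced by the derivative of $Q$.

Choose a nonzero functional annihilating the image of $Q_{p}$. Its component on $(0,1)$-forms is $\re\int\psi\wedge\,\cdot\,$ for a $(1,0)$-form $\psi$ with values in the dual bundle. We have $\psi\ne0$; in case (2) this is because $dh\neq0$. Away from $z_{0}$ the form $\psi$ solves the adjoint equation, so its zeros are isolated.

Let $\dot J$ be a variation of $J$ which vanishes along $u(\Sigma)$ and is supported near an unmarked injective point. With the curve held fixed, it is tangent to $\St$. It changes $\D_{\Lambda}(y,\eta)$ by $(\nabla_{\eta}\dot J)\,du\,j$. This term depends only on $\eta^{N}$, and the normal derivative of $\dot J$ can be prescribed freely.

If $\eta^{N}\ne0$, choose the injective point so that both $\eta^{N}$ and $\psi$ are nonzero there. Then some $\dot J$ satisfies
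\[
\re\int\psi\wedge(\nabla_{\eta}\dot J)\,du\,j\ne0 .
\]
It follows that $d\Phi(p)$ has rank at least $\dim\mathcal N$. So near $p$ the set $\Phi^{-1}(0)$ lies in a submanifold whose projection has negative index. Countably many such submanifolds cover all the failures, and their projections are meagre by the Sard--Smale theorem.
\end{proof}

\begin{proposition}\label{p:saddle}
Let $u$ be a regular curve, not necessarily simple, with $c_{1}(u)\ge2$. Assume that all its critical points are ordinary cusps and that $z_{0}$ is not one of them. Let $h$ be a function with $dh\ne0$ at $u(z_{0})$. Then there are curves $(j',u')$ arbitrarily close to $(j,u)$ with $h(u'(z_{0}))>h(u(z_{0}))$.
\end{proposition}

\begin{proof}
We may assume that $dh(\eta(z_{0}))=0$ on $\ker\D$, since otherwise a first order variation suffices. Regard $\D$ as a surjection onto $L^{p}$, with $\eta\in W^{1,p}$ and $p>2$. Then there is an integrable $(1,0)$-form $\psi\neq0$, with values in the complex dual of $u^{*}TX$, such that
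\begin{equation}\label{e:multiplier}
dh(\eta(z_{0}))=\re\int_{\Sigma}\psi\wedge\D(y,\eta)\qquad\text{for all }(y,\eta).
\end{equation}
It is smooth away from $z_{0}$. Taking $\eta=0$ shows that $\psi$ annihilates $T$. So $\psi$ is a section of $T^{*}\Sigma\otimes N_{u}^{*}$, a line bundle of degree
\[
(2g-2)-\big(c_{1}(u)-(2-2g+\kappa)\big)=\kappa-c_{1}(u).
\]
Away from $z_{0}$ it solves a real linear Cauchy--Riemann equation. By the similarity principle its zeros count positively, and by integrability it has at most a simple pole at $z_{0}$. Hence $\psi$ has at most $\kappa-c_{1}(u)+1<\kappa$ zeros. There are $\kappa$ cusps, so $\psi$ is nonzero at some cusp $z_{1}$.

Choose coordinates at $z_{1}$ and $u(z_{1})$ with $J(0)=i$ and
\[
u(z)=(z^{2},z^{3})+O(|z|^{4}).
\]
Write $\psi=\psi_{z}\,dz$. The covector $\psi_{0}$ is complex linear, nonzero, and kills $(1,0)$. Therefore $\gamma=\psi_{0}(0,1)$ is nonzero.

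For $\tau\in\C$, let $w$ be a vector field equal to $\tau/z$ near $z_{1}$ and supported in a small disk not containing $z_{0}$. By Lemma \ref{l:tangential} and regularity, there is a smooth path of solutions $(j_{s},u_{s})$ with initial velocity $(L_{w}j,du(w))$. Let $\varphi_{s}$ be the flow of $w$. On each compact subset of $\Sigma\setminus\{z_{1}\}$, the pairs $(\varphi_{s}^{*}j,u\circ\varphi_{s})$ form a second path of solutions with the same initial velocity.

The difference $(y_{2},\eta_{2})$ of the second derivatives of the two paths at $s=0$ therefore satisfies $\D(y_{2},\eta_{2})=0$ on $\Sigma\setminus\{z_{1}\}$. Since $w=0$ near $z_{0}$,
\begin{equation}\label{e:second}
\frac{d}{ds}\Big|_{0}h(u_{s}(z_{0}))=0,\qquad
\frac{d^{2}}{ds^{2}}\Big|_{0}h(u_{s}(z_{0}))=dh(\eta_{2}(z_{0})).
\end{equation}

Near $z_{1}$ we have
\[
\eta_{2}=\ddot u_{0}-du(\ddot\varphi_{0})-d^{2}u(w,w),
\]
and $\ddot u_{0}$ is bounded. Moreover
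\[
d^{2}u(w,w)=\frac{\tau^{2}}{z^{2}}(2,6z)+O(1)
=du\Big(\frac{\tau^{2}}{z^{3}}\Big)+\Big(0,\frac{3\tau^{2}}{z}\Big)+O(1).
\]
As $\psi$ kills the image of $du$, this gives
\[
\psi_{z}(\eta_{2})=-\frac{3\gamma\tau^{2}}{z}+O(1).
\]

Let $\beta$ be a radial cutoff which is $0$ on $\{|z|\le\ep\}$ and $1$ outside $\{|z|\le2\ep\}$, with $|d\beta|=O(1/\ep)$. Then $\D(\beta y_{2},\beta\eta_{2})=2\,\dbar\beta\otimes\eta_{2}$, and \eqref{e:multiplier} yields
\[
dh(\eta_{2}(z_{0}))=\re\Big(-6\gamma\tau^{2}\int\frac{dz}{z}\wedge d\beta\Big)+O(\ep)
=\re\big(12\pi i\,\gamma\tau^{2}\big)+O(\ep).
\]
Let $\ep\to0$, and choose $\tau$ so that the limit is positive. By \eqref{e:second}, $h(u_{s}(z_{0}))>h(u(z_{0}))$ for small $s\ne0$.
\end{proof}

\section{The construction of a positive surface}\label{s:surface}

Near its boundary, a cap is identified with a collar $[0,\delta)\times Y$ carrying the form $d(e^{r}\alpha)$. We write $P_{T}$ for $P$ with $[-T,0]\times Y$ attached. If $(W,\omega_{W})$ is a strong filling and $\ep>0$ is small, then the boundary of $(W,\ep\omega_{W})$ is identified with a graph in $\{r<-T\}$. Attaching the region above this graph produces a closed connected symplectic manifold containing $P_{T}$ and $W$ as disjoint subsets.

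\begin{theorem}\label{t:surface}
Suppose that $(Y,\xi)$ has a strong filling and a uniruled cap $(P,\omega)$. After a small perturbation of $\omega$ in the interior of $P$ and a rescaling, $P_{T}$ contains a positive surface for some $T$.
\end{theorem}

We use the following result of approximately holomorphic geometry.

\begin{theorem}[Donaldson \cite{Do}, Mohsen \cite{Mo}]\label{t:mohsen}
Let $(X,\omega)$ be a closed symplectic manifold with a compatible $J$, and let $E$ be a Hermitian line bundle with a connection of curvature $-i\omega$. Let $Y\subset X$ be a closed real hypersurface, and put $\xi=TY\cap JTY$. There are $M,\mu>0$ and, for all large $k$, sections $s$ of $E^{\otimes k}$ such that
\begin{enumerate}
\item $|s|\le M$, $|\nabla s|\le M\sqrt k$ and $|\dbar s|\le M$;
\item $|\nabla s|\ge\mu\sqrt k$ wherever $|s|\le\mu$;
\item $\big|\nabla s|_{\xi}\big|\ge\mu\sqrt k$ at the points of $Y$ where $|s|\le\mu$.
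\end{enumerate}
\end{theorem}

Properties (1) and (2) are Donaldson's theorem. Property (3) is Mohsen's transversality along the complex tangencies of a hypersurface; see also \cite{IMP}. It is achieved by an arbitrarily small approximately holomorphic perturbation, which preserves (2).

\begin{proof}[Proof of Theorem \ref{t:surface}]
Close up $P$ with a filling to obtain an auxiliary manifold $X$. Put $\lambda=e^{r}\alpha$, and let $\beta$ be a cutoff equal to $1$ near $Y$. After a small perturbation of $\omega$ away from $Y$ and a rescaling, the class of $(\omega-d(\beta\lambda))/2\pi$ in $H^{2}(X,Y;\R)$ is integral, and $P$ is still uniruled. So there is a line bundle $E$ with curvature $-i\omega$, together with a trivialization near $Y$ in which $\nabla=d-i\lambda$. Its relative Chern class on $P$ is $[\omega,\alpha]/2\pi$.

Choose a compatible $J$ which, along $Y$, preserves $\xi$ and sends $\partial_{r}$ to the Reeb field $R$. Let $s$ be given by Theorem \ref{t:mohsen} with $k$ large. Then $C_{+}=s^{-1}(0)\cap P$ is a symplectic surface, transverse to $Y$, whose boundary is a link $B\subset Y$.

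In the trivialization, $s|_{Y}$ is a function $\sigma=\rho e^{i\theta}$. It satisfies $d\sigma|_{\xi}=\nabla s|_{\xi}$ and $d\sigma(R)=ik\sigma+O(\sqrt k)$. Hence on $Y\setminus B$,
\begin{equation}\label{e:page}
e^{\rho}\,d(e^{-\rho}\alpha)\wedge\rho\,d\theta
=\Big(k\rho+O(\sqrt k)+\det\big(d\sigma|_{\xi}\big)\Big)\,\alpha\wedge d\alpha .
\end{equation}
By (1) the determinant is at least $-M^{2}$ everywhere. By (1) and (3) it is at least $\mu^{2}k/4$ where $\rho\le\mu$. Treating the regions $\rho\le\mu$ and $\rho\ge\mu$ separately, we see that \eqref{e:page} is positive for large $k$. So $\{\theta=0\}$ is a surface on which $d(e^{-\rho}\alpha)$ is an area form. This says that the interior of
\[
C_{-}=\{(r,y)\in(-\infty,0]\times Y:\ \sigma(y)+r=0\}
\]
is symplectic. The surface $C_{-}$ has boundary $B$ and lies in $\{r\ge-M\}$.

We now join $C_{+}$ to $C_{-}$. By (1) and (3), the link $B$ has a unit tangent field $t$ with $\alpha(t)$ bounded below by a positive constant independent of $k$. The tangent planes of $C_{+}$ are within $O(k^{-1/2})$ of complex lines, and $dr(-Jt)=\alpha(t)$. So along $B$ they contain a vector $n_{+}$ with
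\[
dr(n_{+})=1,\qquad \omega(n_{+},t)>0 .
\]
The tangent planes of $C_{-}$ contain $n_{-}=\partial_{r}-m$, where $m\in\xi$ and $d\sigma(m)=1$. Since $|m|=O(k^{-1/2})$,
\[
\omega(n_{-},t)=\alpha(t)-d\alpha(m,t)>0 .
\]
Near $B$, the union $C_{+}\cup C_{-}$ is thus a piecewise smooth graph over the product of $B$ and an $r$-interval. The condition $\omega(n,t)>0$ is convex in $n$, so smoothing in the variable $r$ gives a closed embedded symplectic surface $C\subset P_{T}$, where $T=M+1$.

Up to this smoothing, $C$ is the zero set of the section which equals $s$ on $P$ and $\sigma+r$ on the collar. At $r=-T$ this section is homotopic to a constant through nonvanishing sections. Every component of $C$ meets $C_{+}$, because the collar is exact. So the symplectic orientation of $C$ agrees with its orientation as a zero set, and $[C]$ is dual to $k[\omega,\alpha]/2\pi$.

Since $P$ is uniruled, $c_{1}(C)>0$, so some component $C_{0}$ has $c_{1}(C_{0})>0$. It also satisfies
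\[
C_{0}\cdot C_{0}=C_{0}\cdot C=\frac{k}{2\pi}\int_{C_{0}}\omega>0 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Most of this section is devoted to the following proposition.

\begin{proposition}\label{p:sweep}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold, let $J$ be tame, and let $K$ be a local maximum set containing no curve. Then $X\setminus K$ contains no positive surface.
\end{proposition}

We argue by contradiction, and begin by fixing some choices.

Take a counterexample with $b_{2}(X)$ as small as possible. After a small perturbation and a rescaling, $[\omega]$ is integral. So there is a positive surface $C\subset X\setminus K$ of least area, and we call this area $a$. Change $J$ away from $K$ to make $C$ holomorphic.

Apply Theorem \ref{t:compact} with $E=2a$ to obtain $\ep$, and put
\[
N=\{x\in X: d(x,K)\ge\ep\}.
\]
The following statements hold for every $J'$ sufficiently close to $J$:
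\begin{itemize}
\item Every $J'$-holomorphic curve in $N$ of area at most $2a$ lies in the interior of $N$. Otherwise compactness would give a $J$-holomorphic curve of area at most $2a$ at distance exactly $\ep$ from $K$.
\item A small isotopy makes $C$ a $J'$-holomorphic curve in $N$, since $C$ is regular. We keep the name $C$.
\end{itemize}

For each $q$ in a countable dense subset of $X$, choose a smooth function $h_{q}$ equal to $-d(\cdot,q)^{2}$ on the ball about $q$ whose radius is half the injectivity radius. Fix a $J'$ as above which satisfies Proposition \ref{p:generic} for these functions. Until the end of the proof of Proposition \ref{p:sweep}, all curves are $J'$-holomorphic.

\begin{lemma}\label{l:area}
Every simple curve in $N$ with $c_{1}\ge1$ has area at least $a$.
\end{lemma}

\begin{proof}
Suppose that the curve has negative square. By \eqref{e:adj} it is an exceptional sphere. By Lemma \ref{l:modify}(3) we can blow it down away from $K$ and keep a positive surface in the complement of $K$. The structure $J$ near $K$ extends to a tame structure on the blow-down. This is a counterexample with smaller $b_{2}$, which is impossible.

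So the square is nonnegative. Lemma \ref{l:modify}(2) then gives a positive surface in $X\setminus K$ with the same area.
\end{proof}

Let $e$ be the minimum of $2a$ and the areas of the simple curves in $N$ with $c_{1}\ge2$. Call a simple curve in $N$ \emph{lean} if one of the following holds:
\begin{itemize}
\item it has $c_{1}\ge2$ and area $e$;
\item it has $c_{1}=1$ and area $a$, and $e=2a$.
\end{itemize}

\begin{lemma}\label{l:lean}
Let $\sum m_{i}C_{i}$, with $m_{i}\ge1$, be a combination of simple curves in $N$. Assume that it has $c_{1}\ge2$ and area $e$, or that it has $c_{1}=1$ and area $a=e/2$. Then every $C_{i}$ is lean. In the second case there is one term, and it has multiplicity one.
\end{lemma}

\begin{proof}
Consider the first case. If some $C_{i}$ has $c_{1}\ge2$, then its area is at least $e$, so it is the whole combination. Otherwise the terms with $c_{1}=1$ have total multiplicity at least $2$, and each has area at least $a$ by Lemma \ref{l:area}. Since $e\le2a$, we conclude that $e=2a$, that there are no other terms, and that each term has area $a$.

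In the second case some $C_{i}$ has $c_{1}\ge1$. By Lemma \ref{l:area} it is the whole combination.
\end{proof}

Let $A$ be the union of all lean curves, and let $A_{0}$ be the union of the lean curves of genus zero with $c_{1}=1$.

\begin{lemma}\label{l:boundary}
The set $A$ is compact, $A_{0}$ is a finite union of curves, and $A$ has a boundary point outside $A_{0}$.
\end{lemma}

\begin{proof}
By compactness and Lemma \ref{l:lean}, a limit of lean curves is a union of lean curves. So $A$ is compact. The same lemma shows that a sequence of lean spheres with $c_{1}=1$ has a subsequence converging to a simple sphere. These spheres are regular of index $0$, so there are finitely many. In particular $X\setminus A_{0}$ is connected.

If $e<2a$, there is a lean curve with $c_{1}\ge2$. If $e=2a$, then $c_{1}(C)=1$, so $C$ is lean, and it has positive genus because $C\cdot C\ge0$. In both cases $A\setminus A_{0}$ is nonempty. It is a closed subset of $X\setminus A_{0}$, and it is proper because it misses $K$. Hence it has a boundary point there.
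\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sweep}]
Choose $q\notin A$ in our countable set, very close to a boundary point of $A$ outside $A_{0}$. Let $x$ be a point of $A$ nearest to $q$, and put $h=h_{q}$. Then $x\notin A_{0}$, the function $h|_{A}$ has a local maximum at $x$, and $dh(x)\ne0$. Write $x=u(z_{0})$ with $u$ lean.

The curve $u$ lies in the interior of $N$. So all nearby curves lie in $N$, and by Lemma \ref{l:lean} they lie in $A$. Since $u$ is regular, it follows that $dh(\eta(z_{0}))=0$ on $\ker\D$. By Proposition \ref{p:generic}(2), all critical points of $u$ are ordinary cusps, and $z_{0}$ is not one of them.

If $c_{1}(u)\ge2$, let $\tilde u=u$. If $c_{1}(u)=1$, then $u$ has positive genus because $x\notin A_{0}$, and we let $\tilde u$ be a connected unbranched double cover of $u$. In both cases $\tilde u$ has $c_{1}\ge2$ and area $e$, and it is regular by Proposition \ref{p:generic}(1). Its critical points are ordinary cusps, and a lift $\tilde z_{0}$ of $z_{0}$ is not one of them.

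Proposition \ref{p:saddle} now gives curves $u'$ arbitrarily close to $\tilde u$ with $h(u'(\tilde z_{0}))>h(x)$. These curves lie in $N$ and have $c_{1}\ge2$ and area $e$. By Lemma \ref{l:lean} their images lie in $A$. This contradicts the local maximality of $h|_{A}$ at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:levi}]
If both alternatives fail, Lemma \ref{l:kernel} gives a local maximum set $K\subset Z$ containing no curve. The given positive surface lies in $X\setminus K$, contradicting Proposition \ref{p:sweep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $(W,\omega_{W})$ be a strong filling. Take $P_{T}$ from Theorem \ref{t:surface}, and attach $(W,\ep\omega_{W})$ as in Section \ref{s:surface}. We obtain a closed manifold $(X,\omega)$ in which $X\setminus W$ contains a positive surface. Every tame $J$ on $W$ extends to a tame structure on $X$. So Theorem \ref{t:levi} gives:
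\begin{equation}\label{e:star}
\parbox{0.8\textwidth}{if $J$ is tame and $W$ contains no $J$-holomorphic curve, then $W$ has a strictly $J$-plurisubharmonic function.}
\end{equation}

We first prove (2). A Liouville filling contains no curve, by Stokes' theorem. Choose a tame $J$ with $J\xi=\xi$, and apply \eqref{e:star} and Lemma \ref{l:weinstein}. The forms $(1-t)\lambda+t\lambda_{\phi}$ give the required homotopy.

For (1), it suffices in the same way to find a tame $J$ with $J\xi=\xi$ for which $W$ contains no curve. Let $\Omega\in H^{2}(X;\R)$ be the extension by zero of the class $[\omega,\alpha]$ of the cap. Then $[\omega]=\Omega+O(\ep)$, so $c_{1}\cdot[\omega]>0$ for small $\ep$. Taubes \cite{Ta} proved that $c_{1}\cdot[\omega]\le0$ whenever $b^{+}>1$. Hence $b^{+}(X)=1$. By Stokes' theorem,
\[
\Omega^{2}=\int_{P}\omega^{2}+\int_{Y}\alpha\wedge d\alpha>0 ,
\]
so the intersection form is negative definite on the classes on which $\Omega$ vanishes.

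Choose a tame $J$ with $J\xi=\xi$ which is generic in the interior of $W$. Suppose that $W$ contains a simple curve, of genus $g$ and class $\mathsf A$. By Lemma \ref{l:weinstein} it lies in the interior, so its index is nonnegative, that is, $c_{1}(\mathsf A)\ge1-g$. The class $\mathsf A$ has positive area and $\Omega(\mathsf A)=0$. Therefore
\[
0>\mathsf A\cdot\mathsf A\ge c_{1}(\mathsf A)+2g-2\ge g-1 .
\]
So $g=0$, the square is $-1$, and equality holds in \eqref{e:adj}. The curve is an exceptional sphere, which contradicts minimality.

Finally we prove (3). By \cite[Theorem 1.1]{CE} we may assume that the two Weinstein structures come from Stein structures $(J_{0},\phi_{0})$ and $(J_{1},\phi_{1})$, with $\phi_{0}=\phi_{1}=0$ on $Y$. Let $\lambda_{t}$ be a Liouville homotopy between them, inducing contact structures $\xi_{t}$. By Gray's theorem each $(Y,\xi_{t})$ has a uniruled cap. Join $J_{0}$ to $J_{1}$ by $d\lambda_{t}$-tame structures $J_{t}$ with $J_{t}\xi_{t}=\xi_{t}$.

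By \eqref{e:star} and Lemma \ref{l:weinstein}, each $J_{t}$ admits a strictly plurisubharmonic function having $Y$ as its regular maximal level set, at level $0$. This condition is open in $t$ and convex in the function. A partition of unity in $t$ therefore gives a smooth path $\phi_{t}$ of such functions from $\phi_{0}$ to $\phi_{1}$. After a small perturbation it is a path of generalized Morse functions. As in Lemma \ref{l:weinstein}, the pairs $(-d\phi_{t}\circ J_{t},\phi_{t})$ then form a Weinstein homotopy.
\end{proof}

\appendix
\section{Additional details for Section \ref{s:general}}\label{a:details}

\begin{proof}[Proof of Lemma \ref{l:oka}]
All constants below depend only on $J$ and the metric. Give $X\times X$ the structure $J\oplus J$. Using one of finitely many local unitary frames, regard $\nu(x,y)=\exp_{x}^{-1}(y)$ as a $\C^{2}$-valued function near the diagonal. Then $F=-\log|\nu|^{2}$.

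On the diagonal, $d\nu(v,w)=w-v$ is complex linear. The real components $\nu_{1},\dots,\nu_{4}$ are coordinates transverse to the diagonal, so
\begin{equation}\label{e:dbarnu}
\dbar\nu=\sum_{m=1}^{4}\nu_{m}a_{m}
\end{equation}
for smooth $\C^{2}$-valued forms $a_{m}$.

\emph{The choice of $\zeta$.} Put $y=u(0)$, and let $\ell\subset T_{y}X$ be the tangent line of $u$. The hypothesis says that $\re\langle d\nu(0,w),\nu\rangle=0$ for all $w\in\ell$. Since $\ell$ is complex, \eqref{e:dbarnu} gives
\[
\langle\partial\nu(0,w),\nu\rangle=O(|\nu|^{2}|w|).
\]
For small $\delta$, the complex line $\partial\nu(0,\ell)$ is therefore almost orthogonal to $\C\nu$. So for each $v\in T_{x}X$ there is a unique $w(v)\in\ell$ with
\begin{equation}\label{e:radial}
\partial\nu(v,w(v))\in\C\nu .
\end{equation}
The map $v\mapsto w(v)$ is complex linear, and $|w(v)|\le2|v|$. Choose $\zeta$ with $\zeta(x)=0$ and $du(0)\,d\zeta(v)=w(v)$.

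\emph{Reduction to $X\times X$.} Let $p(z)$ be a holomorphic disk through $x$ with derivative $v$. Then $\zeta(p(z))=\tau z+O(|z|^{2})$ for some $\tau\in\C$. The derivative of $F(x,u(\cdot))$ vanishes at $0$, so
\[
f(p(z))=F\big(p(z),u(\tau z)\big)+O(|z|^{3}).
\]
The map $z\mapsto(p(z),u(\tau z))$ is holomorphic with derivative $V=(v,w(v))$. Hence
\[
\Lev_{f}(v)=\Lev_{F}(V),\qquad |df|_{v}=|dF|_{V}.
\]
In particular, these quantities do not involve the second derivatives of $u$.

\emph{The estimate.} Let $|v|=1$. Choose a small holomorphic disk $q$ in $X\times X$ through $(x,y)$, with derivative $V$ and with uniformly bounded $C^{2}$ norm. Put $n=\nu\circ q$ and $H=|n|^{2}$. By \eqref{e:radial}, $n_{z}(0)=\gamma\,n(0)$ for some $\gamma\in\C$. By \eqref{e:dbarnu}, $n_{\bar z}=\sum n_{m}b_{m}$, where the $n_{m}$ are the real components of $n$ and the $b_{m}$ are bounded in $C^{1}$. So at $z=0$,
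\[
|n_{\bar z}|=O(|n|),\qquad |n_{z\bar z}|=O\big((1+|\gamma|)|n|\big).
\]
It follows that
\begin{align*}
H_{z}&=\langle n_{z},n\rangle+\langle n,n_{\bar z}\rangle=\big(\gamma+O(1)\big)H,\\
H_{z\bar z}&=|n_{z}|^{2}+|n_{\bar z}|^{2}+2\re\langle n_{z\bar z},n\rangle=\big(|\gamma|^{2}+O(1+|\gamma|)\big)H .
\end{align*}
The terms quadratic in $\gamma$ cancel in
\[
\Lev_{F}(V)=-4\Big(\frac{H_{z\bar z}}{H}-\frac{|H_{z}|^{2}}{H^{2}}\Big),
\]
so $\Lev_{F}(V)=O(1+|\gamma|)$. Finally, $|\gamma|\le|H_{z}|/H+O(1)\le|dF|_{V}+O(1)$. This proves the lemma.
\end{proof}

\end{document}
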